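\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\bd}{\partial\mathbb{H}^{2}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\AdS}{\mathrm{AdS}}

\title[Geometric limits of positive representations]{Geometric limits of positive representations\\ have polygonal ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed oriented surface of genus $g\geq 2$. We describe the non-degenerate geometric limits of arbitrary sequences of $\Theta$-positive representations of $\pi_{1}(S)$, in every rank. The limit curve is a finite polygon, or it is invariant under an abelian group and has an explicit form, or it is the limit set of a subsurface group completed by periodic polygonal ends. The number of edges in a period is at most $2000g$, whatever the Lie group. In particular, every Zariski dense Chabauty limit of Hitchin subgroups of fixed genus is discrete and finitely generated. For anti-de Sitter three-manifolds the edges are light-like segments, so the ends of wild structures appear in arbitrary degenerations as the only infinite polygonal ends.
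\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
By work of Mess (\cite{Mess}), a globally hyperbolic maximal anti-de Sitter three-manifold with closed Cauchy surface $S$ is encoded by a pair of Fuchsian representations of $\pi_{1}(S)$, which preserves a circle in $\partial_{\infty}\AdS_{3}$. Tamburelli (\cite{Twild}) constructed \emph{wild} structures on punctured surfaces from quadratic differentials with higher order poles. Their invariant circle is a Cantor limit set whose gaps are filled by periodic chains of light-like segments. He expected these structures to be relevant to the degeneration of closed ones along general diverging sequences. The question makes sense in every higher Teichm\"uller space: what can the invariant circles of genus $g$ converge to?

The answers we know of concern rank at most two and come from harmonic maps and holomorphic differentials. Pinching sequences were studied by Loftin (\cite{Loftin}) for convex projective surfaces and by Tamburelli (\cite{Tpinch}) in anti-de Sitter geometry. Gupta (\cite{Gupta}) and Pan and Wolf (\cite{PW}) obtained crowned surfaces as targets of limits of harmonic maps. Building on Dumas and Wolf (\cite{DW}), Nie related poles of cubic differentials to polygonal ends (\cite{Npoles}) and found regular polygons as the limits along rays (\cite{Nlimit}). The latter paper also reports work of Dumas and Wolf on sequences whose conformal structures stay in a compact set. In higher rank minimal surfaces no longer parameterise the representations (\cite{SS}). There, degenerations have been studied through buildings, currents and real closed fields (\cite{BP}, \cite{BIPP}, \cite{FTWZ}), which in particular yield decompositions of $S$ according to the growth of lengths. Our concern is instead with the limits of the groups and of the circles themselves.

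We show that polygonal ends are a general phenomenon, for all sequences and in all ranks. We work with the $\Theta$-positive representations of Guichard, Labourie and Wienhard (\cite{GLW}), which we simply call positive. They include Hitchin representations, maximal representations into Hermitian groups of tube type, and the holonomies studied by Mess. Such a representation $\rho_{n}:\pi_{1}(S)\to G$ has discrete image $\Gamma_{n}$ and preserves a circle $\Lambda_{n}$ in a flag manifold $\F$. Along a subsequence, $\Gamma_{n}$ converges to a closed subgroup $\Gamma$ in the Chabauty topology and $\Lambda_{n}$ converges to a compact set $\Lambda$ in the Hausdorff topology. We call $(\Gamma,\Lambda)$ a \emph{geometric limit}. It is \emph{non-degenerate} if $\Lambda$ contains three pairwise transverse flags. An \emph{edge} is a closed arc of $\Lambda$, possibly a point, in which no two flags are transverse.\\

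{\bf Theorem A.} {\it Let $(\Gamma,\Lambda)$ be a non-degenerate geometric limit of positive representations $\rho_{n}$ of a closed surface group of genus $g$. Then $\Lambda$ is a topological circle, and one of the following holds.
\begin{enumerate}[(1)]
\item $\Lambda$ is a union of at most $2000g$ edges.
\item $\Gamma$ is abelian and not discrete, and $\Lambda$ is a union of at most $40$ edges and at most two orbits of $\Gamma$.
\item $\Gamma$ is discrete and infinite cyclic, and $\Lambda$ is the union of the $\Gamma$-translates of at most $2000g$ edges.
\item $\Gamma$ is discrete. After passing to a subsequence and changing the markings, the restrictions of $\rho_{n}$ to an essential subsurface $F\subset S$ of negative Euler characteristic converge to an isomorphism $\pi_{1}(F)\to\Gamma$. There is a continuous monotone equivariant map from $\Lambda$ onto the circle at infinity of a finite area hyperbolic metric on the interior of $F$, such that:
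\begin{itemize}
\item points in distinct fibres are transverse;
\item the fibre over a non-parabolic point is a single point of the limit set of $\Gamma$;
\item the fibre over a parabolic point with stabiliser $\langle\delta\rangle$ is the union of the $\langle\delta\rangle$-translates of at most $2000g$ edges.
\end{itemize}
\end{enumerate}}

\medskip
The bound on the number of edges comes from an inequality of Gauss--Bonnet type. Call a closed arc $A\subset\Lambda$ \emph{wandering} if $\gamma A\cap A=\emptyset$ for every $\gamma\in\Gamma\setminus\{1\}$. We allow $A=\Lambda$ when $\Gamma$ is trivial. Conjugating $\rho_{n}$ by sequences $h^{1}_{n},\dots,h^{r}_{n}\in G$ may produce several limits. We call them \emph{independent} if $h^{i}_{n}\rho_{n}(\beta_{n})(h^{j}_{n})^{-1}$ leaves every compact set for all $i\neq j$ and all choices of $\beta_{n}\in\pi_{1}(S)$.\\

{\bf Theorem B.} {\it Consider $r$ independent non-degenerate geometric limits of a sequence of positive representations, all with discrete limit group. If the $i$-th limit curve has a wandering arc containing $m_{i}$ pairwise transverse flags, then
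\[
	m_{1}+\dots+m_{r}\leq 120\,(2g-2+r)\ .
\]}

The constant does not depend on $G$. Linear growth in $g$ is optimal already for $\PSL(3,\R)$ (Remark \ref{rem:linear}). In the most studied cases the edges can be described further.\\

{\bf Theorem C.} {\it For maximal representations into $\SO_{0}(2,d)$, and in particular for anti-de Sitter three-manifolds, every edge is a light-like segment. For Hitchin representations into a split group with $\ell$ positive roots, the edges in Theorem A can be chosen so that each is a union of at most $\ell$ arcs, on each of which the projection to the quotient of $G$ by some maximal parabolic subgroup is constant.}\\

Thus, in anti-de Sitter geometry, the ends in cases (3) and (4) are made of finitely many light-like segments and of the light-like polygonal ends of \cite{Twild}. In particular they contain no space-like arc. For $\PSL(d,\R)$, one of the subspaces of the flag is constant along each of the arcs in Theorem C. In rank two these arcs lie in projective lines, whereas in rank three they can be graphs of singular functions (Remark \ref{rem:singular}).

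The following consequence involves the groups only.\\

{\bf Corollary D.} {\it Every Zariski dense Chabauty limit of positive surface subgroups of genus $g$ is discrete and finitely generated. It is the image of a positive representation of an essential subsurface of $S$.}\\

Quasi-Fuchsian groups behave differently: their geometric limits can be infinitely generated (\cite{Thurston}, \cite{OS}). We do not determine which of the curves allowed by Theorem A occur in a given genus, and we have not optimised the constants.

The proofs use no differential equations. To a finite set of transverse flags in $\Lambda$ we associate, for each $n$, a compact convex set in the universal cover of $S$, which we call its core. It is a hyperbolic version of the depth regions of Tukey (\cite{Tukey}). Positivity forces the deck transformations that make the core overlap itself to stay bounded in $G$. When there are none, the core embeds in $S$, and we bound the number of flags by counting its neighbours, in the spirit of Fejes T\'oth's treatment of packings by convex sets (\cite{FT}).

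\subsection*{Outline of the paper} Section \ref{sec:background} collects what we need about positivity. In Section \ref{sec:curve} we parameterise the limit curve and study transversality along it. Cores are introduced in Section \ref{sec:cores}, where we prove Theorem B. The limit group is identified in Section \ref{sec:group}. Theorems A and C and Corollary D are proved in Section \ref{sec:ends}.

\section{Background material}\label{sec:background}
We fix a closed oriented hyperbolic surface $S=\pi\backslash\h^{2}$ of genus $g\geq 2$, where $\pi=\pi_{1}(S)$. On an oriented circle, $[a,b]$ is the closed arc running from $a$ to $b$, and the complement of a point carries the induced linear order. A subsurface is essential if it is compact, connected and $\pi_{1}$-injective. A set of flags is called transverse if its elements are pairwise transverse.

\subsection{Positivity}
Let $\mathfrak{g}$ be a real semisimple Lie algebra without compact factors, with a $\Theta$-positive structure on each simple factor, and let $\F$ be the corresponding flag manifold. As in \cite{GLW}, it is convenient to use the group $G$ of all automorphisms of $\mathfrak{g}$ that act on $\F$. It has finitely many components and contains the adjoint group. Representations into other groups with Lie algebra $\mathfrak{g}$ are understood to be composed with the adjoint representation.

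Fix transverse flags $f_{\infty}$ and $f_{0}$, and let $L$ be the stabiliser of this pair. The unipotent radical $U$ of the stabiliser of $f_{\infty}$, with Lie algebra $\mathfrak{u}$, acts simply transitively on the flags transverse to $f_{\infty}$. We use the following properties of the positive semigroup $N\subset U$ (\cite[Theorems 1.3--1.5]{GW}).
\begin{enumerate}[(P1)]
\item $Nf_{0}$ is a connected component of the set of flags transverse to both $f_{\infty}$ and $f_{0}$. In particular, if $u\in\Nb$ and $uf_{0}$ is transverse to $f_{0}$, then $u\in N$.
\item There are closed acute convex cones $c_{\alpha}\subset\mathfrak{u}_{\alpha}$, for $\alpha\in\Theta$, and roots $\alpha_{1},\dots,\alpha_{s}\in\Theta$ such that $\Nb=\{\exp(v_{1})\cdots\exp(v_{s})\ |\ v_{i}\in c_{\alpha_{i}}\}$.
\end{enumerate}
The weight spaces $\mathfrak{u}_{\alpha}$ are linearly independent modulo $[\mathfrak{u},\mathfrak{u}]$. Hence there is a homomorphism $\chi:U\to\R$ whose differential is positive on every $c_{\alpha}\setminus\{0\}$. From (P2) we obtain:
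\begin{enumerate}[(P3)]
\item[(P3)] $\chi>0$ on $\Nb\setminus\{1\}$. The sets $\Nb\cap\{\chi\leq t\}$ are compact and shrink to $\{1\}$ as $t\to0$.
\end{enumerate}
A triple of flags is \emph{positive} if it is a $G$-translate of $(f_{\infty},f_{0},uf_{0})$ for some $u\in N$. The next lemma is well known, and we include its short proof.

\begin{lemma}\label{lm:proper}
Let $\tau_{n}=(a_{n},b_{n},c_{n})$ be positive triples converging to $\tau=(a,b,c)$.
\begin{enumerate}[(i)]
\item If $a$ is transverse to $b$, then along a subsequence there is a convergent sequence $h_{n}\in G$ such that $h_{n}\tau_{n}=(f_{\infty},f_{0},u_{n}f_{0})$ with $u_{n}\in N$.
\item If $\tau$ is transverse, $h_{n}\in G$, and $h_{n}\tau_{n}$ converges to a transverse triple, then $(h_{n})$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $G$ is transitive on transverse pairs, a convergent sequence in $G$ sends $(a_{n},b_{n})$ to $(f_{\infty},f_{0})$. The group $L$ has finitely many components, and its identity component preserves $Nf_{0}$ by (P1). Composing with one of finitely many elements of $L$ gives (i).

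For (ii) we may pass to subsequences. By (i) and (P1) we may assume that $h_{n}\in L$ and $h_{n}u_{n}h_{n}^{-1}=u'_{n}$, where $u_{n}$ and $u_{n}'$ converge in $N$. Then $h_{n}$ preserves the component $Nf_{0}$, so it normalises $N$. Take a non-empty open set $V\subset N$ so close to the identity that $V^{-1}u_{n}\subset N$ for large $n$. For $v\in V$ we get $\chi(h_{n}vh_{n}^{-1})\leq\chi(u'_{n})$. By (P3), the linear maps induced by $h_{n}$ on $\mathfrak{u}$ are bounded. The same is true for $h_{n}^{-1}$, so by duality $h_{n}$ is also bounded on the opposite nilradical. The two nilradicals generate $\mathfrak{g}$, and the claim follows.
\end{proof}

\subsection{Positive representations and their limits}
By a \emph{positive curve} we mean a continuous map $\xi:\bd\to\F$ that sends triples of distinct points to positive triples. A positive representation $\rho:\pi\to G$ is discrete and faithful, and admits an equivariant positive curve (\cite[Theorem A]{GLW}). This is all we use about such representations. Its invariant circle is $\xi(\bd)$.

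\begin{lemma}\label{lm:monotone}
Let $\xi$ be a positive curve and $(a,b,c)$ a cyclically ordered triple with $\xi(a)=f_{\infty}$, $\xi(b)=f_{0}$ and $\xi(c)\in Nf_{0}$. Write $\xi(s)=u(s)f_{0}$ for $s\neq a$. Then $u(s)^{-1}u(t)\in N$ whenever $s<t$ in $\bd\setminus\{a\}$.
\end{lemma}
\begin{proof}
The flag $u(s)^{-1}u(t)f_{0}$ is transverse to $f_{\infty}$ and $f_{0}$, varies continuously on the connected set $\{s<t\}$, and lies in $Nf_{0}$ for $(s,t)=(b,c)$. Now apply (P1).
\end{proof}

Recall that $\Gamma_{n}=\rho_{n}(\pi)$ converges to $\Gamma$ if every element of $\Gamma$ is the limit of a sequence $\rho_{n}(\gamma_{n})$, and every accumulation point of a sequence of this form lies in $\Gamma$. Passing to a subsequence does not change the limit, and we will do so freely. We say that $x\in\F$ is in the \emph{limit set} of $\Gamma$ if some sequence in $\Gamma$ converges to the constant map $x$ on a dense open subset of $\F$.

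\begin{lemma}\label{lm:discrete}
Either some neighbourhood of the identity meets $\Gamma_{n}$ trivially for all large $n$, and $\Gamma$ is discrete; or, along a subsequence, there are $\beta_{n}\neq1$ with $\rho_{n}(\beta_{n})\to1$, and $\Gamma$ is neither discrete nor compact.
\end{lemma}
\begin{proof}
Only the last assertion needs an argument. The powers of $\rho_{n}(\beta_{n})$ leave every compact set, by steps whose length in a left-invariant metric tends to zero with $n$. So $\Gamma$ meets every sphere centred at the identity.
\end{proof}

\section{Description of the limit curve}\label{sec:curve}
In Sections \ref{subsec:param} and \ref{subsec:edges}, $(\xi_{n})$ is any sequence of positive curves whose images converge to a set $\Lambda$ containing a transverse triple. We fix such a triple and call it the \emph{base triple}.

\subsection{Parameterisation}\label{subsec:param}

\begin{prop}\label{prop:param}
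The set $\Lambda$ is a topological circle. After passing to a subsequence and orienting $\Lambda$, there are orientation preserving homeomorphisms $\theta_{n}:\Lambda\to\bd$ such that $\xi_{n}\circ\theta_{n}$ converges uniformly to the identity of $\Lambda$. Each of the three closed arcs cut by the base triple consists of flags transverse to the opposite vertex.
\end{prop}
\begin{proof}
Let $(a,b,c)$ be the base triple, and choose $a_{n},b_{n},c_{n}\in\bd$ whose images converge to it. We may assume that they are cyclically ordered. Normalise as in Lemma \ref{lm:proper}(i) and write $\xi_{n}(s)=u_{n}(s)f_{0}$. By Lemma \ref{lm:monotone}, the function $\chi\circ u_{n}$ increases strictly on $[b_{n},c_{n}]$ from $0$ to some $T_{n}$. Since $c$ is transverse to $a$ and distinct from $b$, the numbers $T_{n}$ have a finite positive limit.

Parameterise $[b_{n},c_{n}]$ by $\chi\circ u_{n}/T_{n}$. By (P3) the maps $u_{n}:[0,1]\to U$ are bounded and equicontinuous. Any uniform limit is injective, because $\chi$ increases linearly along it. This gives an arc from $b$ to $c$ contained in $\Nb f_{0}$, hence transverse to $a$. We treat the other two arcs in the same way.

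A point of the limit arc from $a$ to $b$ which is transverse to $a$ lies in $\Nb^{-1}f_{0}$, by Lemma \ref{lm:monotone}. As $\Nb\cap\Nb^{-1}=\{1\}$, the two limit arcs ending at $b$ meet only there. The same holds at $a$ and $c$. The reparameterised curves therefore converge uniformly to an embedding of the circle, whose image is $\Lambda$.
\end{proof}

If $\xi_{n}(s_{n})\to x$, then $\theta_{n}^{-1}(s_{n})\to x$. Hence weak cyclic order passes to the limit. For $a\in\Lambda$, let $T(a)$ be the set of points of $\Lambda$ transverse to $a$. It is open, and it is non-empty by Proposition \ref{prop:param}.

\begin{lemma}\label{lm:chart}
The set $T(a)$ is an interval of $\Lambda\setminus\{a\}$. After applying an element of $G$, we have $a=f_{\infty}$ and $x=u(x)f_{0}$ for $x\in T(a)$, with $u(x)^{-1}u(y)\in\Nb$ whenever $x<y$. In particular, transverse triples in $\Lambda$ are positive.
\end{lemma}
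\begin{proof}
Choose $b\in T(a)$ and $c>b$. Normalise the images of $\theta_{n}(a),\theta_{n}(b),\theta_{n}(c)$ by Lemma \ref{lm:proper}(i), and write $\xi_{n}\theta_{n}(x)=u_{n}(x)f_{0}$. Let $x<z<y$ with $x,y\in T(a)$. Then $u_{n}(x)$ and $u_{n}(y)$ converge. By Lemma \ref{lm:monotone}, the elements $u_{n}(x)^{-1}u_{n}(z)$ lie in $N$ and $\chi$ is bounded on them. So $u_{n}(z)$ is bounded, and $z\in T(a)$. The other claims follow by passing to the limit in Lemma \ref{lm:monotone} and using (P1).
\end{proof}

\subsection{Edges}\label{subsec:edges}
We will use Lemma \ref{lm:chart} through the following rules.
\begin{enumerate}[(T1)]
\item If $x$ and $y$ are transverse to $a$, so is every point of the arc between them that does not contain $a$.
\item If $(a,b,c,d)$ is transverse and cyclically ordered, every point of $[d,a]$ is transverse to every point of $[b,c]$.
\item Inside $T(a)$, if an arc has transverse endpoints, then so does every larger arc.
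\item If each component of $\Lambda\setminus\{x,y\}$, with $x\neq y$, contains a transverse triple, then $x$ and $y$ are transverse.
\end{enumerate}
Rule (T1) says that $T(a)$ is an interval, and the others follow from it. In (T2), a point of $[b,c]$ is transverse to $a$ and $d$, hence to $[d,a]$. In (T3), let $x\leq x'<y'\leq y$ with $x'$ transverse to $y'$. Then $x'$ is transverse to $y'$ and $a$, hence to $y$; and $y$ is transverse to $x'$ and $a$, hence to $x$. In (T4), the middle points of the two triples are transverse to $x$, and $y$ lies between them.

\begin{lemma}\label{lm:edges}
Let $A$ be a closed arc of $\Lambda$, or $\Lambda$ itself. If every transverse subset of $A$ has at most $m$ elements, then $A$ is a union of at most $4m$ edges, each contained in some $T(a)$.
\end{lemma}
\begin{proof}
The base triple cuts $A$ into at most four arcs, each contained in some $T(a)$. Let $[y_{0},z]$ be one of them. Define $y_{i+1}$ as the last point of $[y_{i},z]$ that is not transverse to $y_{i}$. By (T3), $[y_{i},y_{i+1}]$ is an edge. It suffices to show that $y_{m}=z$.

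Otherwise put $z_{m}=z>y_{m}$. A point $z_{i}>y_{i}$ is transverse to $y_{i-1}$, and therefore to some $z_{i-1}$ with $y_{i-1}<z_{i-1}<z_{i}$. By descending induction we get $z_{0}<\dots<z_{m}$ with consecutive points transverse. By (T3) these $m+1$ points form a transverse set, a contradiction.
\end{proof}

\subsection{Subgroups with a fixed point}
From now on $(\Gamma,\Lambda)$ is a non-degenerate geometric limit of positive representations $\rho_{n}$ with equivariant curves $\xi_{n}$. If $\rho_{n}(\gamma_{n})\to\gamma$, then
\begin{equation}\label{eq:action}
	\theta_{n}^{-1}\circ\gamma_{n}\circ\theta_{n}\longrightarrow\gamma\quad\text{uniformly on }\Lambda\ .
\end{equation}
Thus every element of $\Gamma$ preserves the orientation of $\Lambda$ and has a fixed point in $\Lambda$.

Let $Z<\Gamma$ be a subgroup with a fixed point in $\Lambda$. We call a component of $\Lambda\setminus\mathrm{Fix}(Z)$ \emph{wide} if it contains two transverse points.

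\begin{lemma}\label{lm:wide}
Suppose that $Z$ is unbounded. Every wide component contains transverse triples arbitrarily close to its terminal endpoint. There are at most two wide components, and the complement of their union is a union of at most $40$ edges.
\end{lemma}
\begin{proof}
Let $J$ be a wide component, with terminal endpoint $q$. As $Z$ has no fixed point in $J$, every orbit in $J$ accumulates at $q$. So we can move a transverse pair to two disjoint subarcs of $J$ as close to $q$ as we wish, in particular inside some $T(a)$. By (T3) this gives a transverse triple.

By Lemma \ref{lm:proper}(ii), $\mathrm{Fix}(Z)$ contains no transverse triple. If there were three wide components, their terminal endpoints would form one, by (T4).

The complement $R$ of the wide components is thus $\Lambda$, or a union of at most two closed arcs. Suppose that it contains a cyclically ordered transverse set $x_{1},\dots,x_{6}$. Each arc $[x_{i},x_{i+1}]$ contains a fixed point, since otherwise it would lie in a wide component. Fixed points chosen in $[x_{1},x_{2}]$, $[x_{3},x_{4}]$ and $[x_{5},x_{6}]$ form a transverse triple by (T2), which is impossible. We conclude by Lemma \ref{lm:edges} with $m=5$.
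\end{proof}

\section{Cores and wandering arcs}\label{sec:cores}

\subsection{The core of a finite set}
\begin{defi}
Let $X\subset\bd$ be finite and let $k\geq1$. An open half-plane of $\h^{2}$ is \emph{$k$-light} for $X$ if its closed arc at infinity contains at most $k$ points of $X$. The \emph{core} $D_{k}(X)$ is the complement in $\h^{2}$ of the union of all $k$-light half-planes.
\end{defi}

The core is convex. It is compact, because finitely many light half-planes cover a neighbourhood of infinity. The following is the usual centrepoint argument.

\begin{lemma}\label{lm:helly}
If $|X|>3k$, then $D_{k}(X)\neq\emptyset$, and every closed convex set $W\subset\h^{2}$ disjoint from $D_{k}(X)$ is covered by two $k$-light half-planes.
\end{lemma}
\begin{proof}
The complements of the light half-planes are closed convex sets, and finitely many of them have compact intersection. So Helly's theorem, in the Klein model, applies to this family. Any three members meet: three half-planes that cover $\h^{2}$ have closed arcs at infinity that cover $\bd$, and $|X|>3k$. This proves the first claim. Once $W$ is added to the family, some three members have empty intersection, and $W$ must be one of them.
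\end{proof}

The genus enters through the next statement, which does not involve $G$.

\begin{prop}\label{prop:count}
Let $X_{1},\dots,X_{r}\subset\bd$ be finite sets with more than $3k$ elements each. If the sets $\beta D_{k}(X_{i})$, indexed by $\beta\in\pi$ and $1\leq i\leq r$, are pairwise disjoint, then
\[
	|X_{1}|+\dots+|X_{r}|\leq24k\,(2g-2+r)\ .
\]
\end{prop}
\begin{proof}
Choose compact convex polygons $Q_{i}$ containing $D_{k}(X_{i})$ in their interior, such that all the translates $\beta Q_{i}$ are still pairwise disjoint. We call these translates \emph{tiles}. Their sides project to geodesic arcs of $S$ with disjoint interiors. Adding a maximal family of further geodesic arcs, we complete them to a geodesic triangulation of $S$ with the same vertices, and we lift it to $\h^{2}$.

Let $S'$ be the complement in $S$ of the interiors of the $r$ projected tiles. By convexity, a side of the triangulation that is not contained in a tile joins two distinct tiles. In particular, a triangle of $S'$ has at most one side on $\partial S'$. Call it \emph{free} if it has none. All vertices lie on $\partial S'$, so the dual graph is a deformation retract of $S'$. Its vertices have valence two, except for the free triangles, which have valence three. As $S'$ has Euler characteristic $2-2g-r$, there are $2(2g-2+r)$ free triangles in $S'$. If $\nu_{i}$ is the number of corners of free triangles at $Q_{i}$, then
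\[
	\nu_{1}+\dots+\nu_{r}=6(2g-2+r)\ .
\]

Go once around $Q_{i}$ and list the sides that leave it. Two consecutive ones belong to a common triangle. Either they have the same far endpoint, or their far endpoints are joined by the third side of that triangle. These third sides form a loop $\sigma$ which is disjoint from $Q_{i}$, and is homotopic to $\partial Q_{i}$ outside the interior of $Q_{i}$. Each side of $\sigma$ is a side of another tile, or is opposite to one of the $\nu_{i}$ corners. The loop cannot lie in a single tile, so $\nu_{i}\geq1$. Since tiles are disjoint, $\sigma$ is contained in the union of $\nu_{i}$ segments and at most $\nu_{i}$ tiles, all disjoint from $Q_{i}$. By Lemma \ref{lm:helly}, it is covered by $4\nu_{i}$ half-planes that are $k$-light for $X_{i}$.

Fix $o\in D_{k}(X_{i})$. Every geodesic ray from $o$ meets $\sigma$, so it enters one of these half-planes. As $o$ lies in none of them, the ray never leaves it again. Their closed arcs at infinity therefore cover $\bd$, and $|X_{i}|\leq4k\nu_{i}$. Summing over $i$ gives the result.
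\end{proof}

\subsection{Overlapping cores}
We say that finite sets $X_{n}\subset\bd$ are \emph{adapted} to a sequence of positive curves $(\xi_{n})$ if they can be labelled as $\{x^{1}_{n},\dots,x^{m}_{n}\}$ so that the flags $\xi_{n}(x^{i}_{n})$ converge to $m$ pairwise transverse flags.

\begin{prop}\label{prop:overlap}
Let $(\xi_{n})$ and $(\xi'_{n})=(h_{n}\xi_{n})$, with $h_{n}\in G$, be sequences of positive curves. Let $X_{n}$ be adapted to the first and $X'_{n}$ to the second. If $D_{5}(X_{n})$ meets $D_{5}(X'_{n})$ for every $n$, then $(h_{n})$ is bounded.
\end{prop}
\begin{proof}
Both cores are non-empty, so both sets have at least six elements. We claim that, for each $n$, the circle $\bd$ can be divided into three half-open arcs, each containing two points of $X_{n}$ and two points of $X'_{n}$.

Start from any point $t^{0}$. Let $t^{1}$ be the first point such that $(t^{0},t^{1}]$ contains at least two points of each set. It then contains exactly two points of one of them. Define $t^{2}$ in the same way starting from $t^{1}$, if this is possible before passing $t^{0}$. Suppose that the procedure fails: either $t^{2}$ does not exist, or the remaining arc contains at most one point of one of the sets. Then the circle is divided into at most three half-open arcs, the last possibly empty. We can label each arc by $X_{n}$ or $X'_{n}$ so that it contains at most two points of its label, and the last at most one.

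Both labels occur, as each set has at least six elements. Arcs with the same label are adjacent, because there are at most three arcs. Merging them, we obtain two complementary arcs $I$ and $I'$ with
\[
	|\overline{I}\cap X_{n}|\leq5\qquad\text{and}\qquad|\overline{I'}\cap X'_{n}|\leq5\ .
\]
The closed half-planes over $\overline{I}$ and $\overline{I'}$ cover $\h^{2}$. They are contained in open half-planes that are $5$-light for $X_{n}$ and for $X'_{n}$ respectively. The two cores are then disjoint, and this contradiction proves the claim.

Let $t^{0}_{n},t^{1}_{n},t^{2}_{n}$ be the three division points. Given any subsequence, pass to a further one along which both sequences of curves converge, as do the images of these points. Any two division points are separated on either side by two points of $X_{n}$. By (T2), the flags $\xi_{n}(t^{i}_{n})$ converge to a transverse triple. Using $X'_{n}$, so do the flags $h_{n}\xi_{n}(t^{i}_{n})$. Lemma \ref{lm:proper}(ii) concludes the proof.
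\end{proof}

We will apply this to translates. If $X_{n}$ is adapted to $(\xi_{n})$ and $\beta_{n}\in\pi$, then $\beta_{n}X_{n}$ is adapted to $\xi_{n}\circ\beta_{n}^{-1}=\rho_{n}(\beta_{n})^{-1}\xi_{n}$. Hence
\begin{equation}\label{eq:overlap}
	\beta_{n}D_{5}(X_{n})\cap D_{5}(X_{n})\neq\emptyset\ \text{ for all }n\quad\Longrightarrow\quad(\rho_{n}(\beta_{n}))\text{ is bounded.}
\end{equation}

\begin{proof}[Proof of Theorem B]
We may discard the limits with $m_{i}\leq15$. Let $(\Gamma^{i},\Lambda^{i})$ be the limit obtained by conjugating by $h^{i}_{n}$, and let $\theta^{i}_{n}$ be given by Proposition \ref{prop:param}. Let $A^{i}$ be the wandering arc, and let $X^{i}_{n}\subset\theta^{i}_{n}(A^{i})$ be the image of its $m_{i}$ transverse points. By Proposition \ref{prop:count} with $k=5$, it is enough to show that the sets $\beta D_{5}(X^{i}_{n})$ are pairwise disjoint for large $n$.

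Suppose that $D_{5}(X^{i}_{n})$ meets $\beta_{n}D_{5}(X^{j}_{n})$ along a subsequence, where $i\neq j$ or $\beta_{n}\neq1$. We apply Proposition \ref{prop:overlap} to the curves $h^{i}_{n}\xi_{n}$ and $h^{j}_{n}\rho_{n}(\beta_{n})^{-1}\xi_{n}$. It shows that $h^{i}_{n}\rho_{n}(\beta_{n})(h^{j}_{n})^{-1}$ is bounded, so $i=j$ by independence. This sequence then subconverges to some $\gamma\in\Gamma^{i}$, and $\gamma\neq1$ by Lemma \ref{lm:discrete}. Since $A^{i}$ is wandering, (\ref{eq:action}) shows that the arcs $\theta^{i}_{n}(A^{i})$ and $\beta_{n}\theta^{i}_{n}(A^{i})$ are eventually disjoint. Then $\h^{2}$ is covered by two open half-planes whose closed arcs at infinity miss $X^{i}_{n}$ and $\beta_{n}X^{i}_{n}$ respectively. So the two cores are disjoint, a contradiction.
\end{proof}

\section{Description of the limit group}\label{sec:group}
A change of marking replaces $\rho_{n}$ by $\rho_{n}\circ\phi_{n}^{-1}$, where $\phi_{n}$ is an automorphism of $\pi$ induced by an orientation preserving homeomorphism of $S$. It affects neither $\Gamma_{n}$ nor $\Lambda_{n}$.

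\begin{prop}\label{prop:group}
Suppose that $\Gamma$ is discrete and that $\Lambda$ contains $22$ pairwise transverse points. After passing to a subsequence and changing the markings, there is an essential subsurface $F\subset S$, possibly a disc or an annulus, such that $\rho_{n}|_{\pi_{1}(F)}$ converges to an isomorphism onto $\Gamma$.
\end{prop}
\begin{proof}
For each $\gamma\in\Gamma$ choose $\gamma_{n}\in\pi$ with $\rho_{n}(\gamma_{n})\to\gamma$. By Lemma \ref{lm:discrete}, two such choices agree for large $n$. For the same reason, a word in elements of $\Gamma$ is trivial if and only if the corresponding word in $\pi$ is trivial for large $n$.

Let $Y\subset\Lambda$ be a transverse set with $22$ elements, and put $Y_{n}=\theta_{n}(Y)$. By Lemma \ref{lm:helly} we can choose $o_{n}\in D_{7}(Y_{n})$. Given a finite set $\Sigma\subset\Gamma$ containing the identity, let $K_{n}\subset\h^{2}$ be the union of the geodesic segments from $o_{n}$ to $\gamma_{n}o_{n}$, for $\gamma\in\Sigma$.

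\emph{Step 1: $K_{n}$ lies in the core of an adapted set.} Consider the finite family of sequences $(\gamma_{n}\theta_{n}(y))_{n}$, with $\gamma\in\Sigma$ and $y\in Y$. Their images under $\xi_{n}$ converge to the flags $\gamma y$. We may assume that their cyclic order, including coincidences, does not depend on $n$. Choose a subfamily whose limits are pairwise transverse, with as many members as possible. Its terms form an adapted set $X_{n}$.

Suppose that a closed arc $I\subset\bd$ contains eight points of $\gamma_{n}Y_{n}$, for some $\gamma\in\Sigma$. By (T1), the limits of the six inner ones are transverse to the limits of all members of the family lying outside $I$. By maximality, $I$ contains at least six points of $X_{n}$. So a half-plane that is $5$-light for $X_{n}$ is $7$-light for $\gamma_{n}Y_{n}$, and
\[
	\gamma_{n}o_{n}\in D_{7}(\gamma_{n}Y_{n})\subset D_{5}(X_{n})\ .
\]
By convexity, $K_{n}\subset D_{5}(X_{n})$.

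\emph{Step 2: $\Sigma$ lies in a subsurface group.} Let $B_{n}=\{\beta\in\pi\ |\ \beta K_{n}\cap K_{n}\neq\emptyset\}$. By Step 1 and (\ref{eq:overlap}), the sets $\rho_{n}(B_{n})$ lie in a fixed compact subset of $G$. By Lemma \ref{lm:discrete} their cardinality is bounded. Along a subsequence we thus have $B_{n}=\{\gamma_{n}\ |\ \gamma\in\Sigma'\}$, for a finite set $\Sigma'\subset\Gamma$ containing $\Sigma$.

Two geodesic segments of $\h^{2}$ have empty or connected intersection. Since $|B_{n}|$ is bounded, $K_{n}$ projects to a connected graph $\mathcal{K}_{n}\subset S$ of bounded size. The image of $\pi_{1}(\mathcal{K}_{n})$ in $\pi$ is $\langle B_{n}\rangle$. Each $\beta\in B_{n}$ is represented by a loop of bounded combinatorial length, namely the projection of a path from $o_{n}$ to $\beta o_{n}$ in $K_{n}\cup\beta K_{n}$. Up to orientation preserving homeomorphism, $S$ contains only finitely many based connected graphs of bounded size. Hence, along a further subsequence, there are changes of marking $\phi_{n}$ such that $\phi_{n}(\gamma_{n})$ is independent of $n$ for every $\gamma\in\Sigma'$.

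The relations among these elements $\gamma_{n}$ are then the same for all $n$, so they are exactly the relations that hold in $\Gamma$. Thus $\gamma\mapsto\gamma_{n}$ extends to an isomorphism
\[
	\langle\Sigma'\rangle\longrightarrow\langle B_{n}\rangle=\pi_{1}(F_{n})\ ,
\]
where $F_{n}$ is the essential subsurface obtained from a regular neighbourhood of $\mathcal{K}_{n}$ by adding the complementary discs.

\emph{Step 3: conclusion.} If $\langle\Sigma'\rangle\neq\Gamma$, we repeat Steps 1 and 2 along the current subsequence, with the same points $o_{n}$, and with a finite set containing $\Sigma'$ and an element outside $\langle\Sigma'\rangle$. After $m$ rounds we obtain, for large $n$, a chain of $m$ nested essential subsurfaces of $S$ with strictly increasing fundamental groups. Each step in such a chain lowers the Euler characteristic or raises the genus, so $m$ is bounded in terms of $g$. The process therefore stops with $\langle\Sigma'\rangle=\Gamma$, and the representations $\rho_{n}\circ\phi_{n}^{-1}$ are as required.
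\end{proof}

\section{Polygonal ends}\label{sec:ends}

\subsection{Non-discrete limits}
\begin{prop}\label{prop:collar}
If $\Gamma$ is not discrete, then case (2) of Theorem A holds.
\end{prop}
\begin{proof}
Take $\beta_{n}\neq1$ with $\rho_{n}(\beta_{n})\to1$, and let $\langle\delta_{n}\rangle$ be the maximal cyclic subgroup of $\pi$ containing $\beta_{n}$. If $\rho_{n}(\gamma_{n})$ converges, then $\rho_{n}(\gamma_{n}\beta_{n}\gamma_{n}^{-1})\to1$. By the Zassenhaus lemma, $\beta_{n}$ and $\gamma_{n}\beta_{n}\gamma_{n}^{-1}$ generate a nilpotent, hence cyclic, subgroup of $\pi$ for large $n$. So $\gamma_{n}$ preserves the axis of $\beta_{n}$, and $\gamma_{n}\in\langle\delta_{n}\rangle$. It follows that $\Gamma$ is abelian.

We let $\pi$ act on $\Lambda$ through $\theta_{n}$. We may assume that the two fixed points of $\delta_{n}$ converge, and their limits are fixed by $\Gamma$. By Lemma \ref{lm:discrete}, we can apply Lemma \ref{lm:wide} to $Z=\Gamma$. It remains to prove that $\Gamma$ is transitive on every wide component $J$.

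On any compact subarc of $J$, and for large $n$, the element $\delta_{n}$ has no fixed point and moves points no further than $\beta_{n}^{\pm1}$. So it converges to the identity there. Given $x<y$ in $J$, we can thus choose integers $k_{n}$ with $\delta_{n}^{k_{n}}x\to y$. We need to show that $\rho_{n}(\delta_{n}^{k_{n}})$ is bounded.

Choose $\eta=\lim\rho_{n}(\delta_{n}^{l_{n}})$ in $\Gamma$ with $\eta x>y$. For large $n$, the integer $k_{n}$ lies between $0$ and $l_{n}$. So for each $z\in J$, the points $\delta_{n}^{k_{n}}z$ accumulate only in the closed subarc $I_{z}\subset J$ between $z$ and $\eta z$. By Lemma \ref{lm:wide}, we can choose $z_{1},z_{2},z_{3}$ so that the arcs $I_{z_{i}}$ are disjoint and each of their three complementary arcs contains a transverse triple. By (T4), every triple in $I_{z_{1}}\times I_{z_{2}}\times I_{z_{3}}$ is transverse. Lemma \ref{lm:proper}(ii) gives the required bound.
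\end{proof}

\subsection{The boundary map}
Suppose now that $\Gamma\cong\pi_{1}(F)$ is as in Proposition \ref{prop:group}, and that $F$ has negative Euler characteristic. Let $\partial_{F}$ be the circle at infinity of a complete finite area hyperbolic metric on the interior of $F$. We use the standard dynamics of Fuchsian lattices. The action of $\Gamma$ on $\partial_{F}$ is minimal, and any finite set can be moved into any open interval. Every non-parabolic point $t$ is conical: there are $\gamma_{j}\in\Gamma$ and $v\neq w$ in $\partial_{F}$ such that $\gamma_{j}^{-1}t\to v$, and $\gamma_{j}\to t$ uniformly on compact subsets of $\partial_{F}\setminus\{w\}$.

\begin{lemma}\label{lm:p}
There is a continuous equivariant monotone map $p:\Lambda\to\partial_{F}$ of degree one. Points in distinct fibres of $p$ are transverse.
\end{lemma}
\begin{proof}
Collapsing the closures of the gaps of the limit set of $\pi_{1}(F)<\pi$ gives a continuous equivariant monotone map $c:\bd\to\partial_{F}$ of degree one. By Helly's selection principle, lifts of $c\circ\theta_{n}$ to the real line subconverge pointwise to the lift of a monotone map $p$. By (\ref{eq:action}), $p(\gamma x)=\gamma p(x)$ whenever $p$ is continuous at $\gamma x$. The points whose whole orbit consists of continuity points form an invariant set with countable complement. Its image is invariant, hence dense in $\partial_{F}$. So the lift of $p$ has no jumps, and $p$ is continuous and equivariant.

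An element of $\Gamma$ moves the base triple into the preimage of any given open interval. The last claim now follows from (T4).
\end{proof}

\begin{lemma}\label{lm:conical}
If $t\in\partial_{F}$ is not parabolic, then $p^{-1}(t)$ is a single point, and it belongs to the limit set of $\Gamma$.
\end{lemma}
\begin{proof}
Write $p^{-1}(t)=[x_{-},x_{+}]$ and take $\gamma_{j}$, $v$, $w$ as above. Choose non-trivial closed intervals $W_{\pm}\subset\partial_{F}$ so that $w,W_{-},v,W_{+}$ are disjoint and cyclically ordered. Then $\gamma_{j}W_{-}$ converges to $t$ from the left and $\gamma_{j}W_{+}$ from the right. Hence the arcs $\gamma_{j}p^{-1}(W_{\pm})$ shrink to $x_{\pm}$.

Pick $a<b<c$ in distinct fibres over $W_{-}$. Let $\Delta_{-}$ be the component containing $b$ of the open set of flags transverse to $a$ and $c$. We claim that $\gamma_{j}\Delta_{-}$ shrinks to $x_{-}$. Use the chart of Lemma \ref{lm:chart} around $x_{-}$. For large $j$, put $u_{j}=u(\gamma_{j}a)^{-1}u(\gamma_{j}c)$ and
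\[
	O_{j}=\{u(\gamma_{j}a)\,u'f_{0}\ |\ u'\in N,\ (u')^{-1}u_{j}\in N\}\ .
\]
Here $\chi(u')\leq\chi(u_{j})\to0$, so by (P3) the open sets $O_{j}$ are relatively compact in $Uf_{0}$ and shrink to $x_{-}$. By (P1), $O_{j}$ contains $\gamma_{j}b$ and is a closed subset of the set of flags transverse to $\gamma_{j}a$ and $\gamma_{j}c$. Thus $\gamma_{j}\Delta_{-}\subset O_{j}$, which proves the claim. In the same way we find a non-empty open set $\Delta_{+}\subset\F$ such that $\gamma_{j}\Delta_{+}$ shrinks to $x_{+}$.

By the Cartan decomposition, along a subsequence we have $\gamma_{j}=k_{j}a_{j}k'_{j}$, where $k_{j}$ and $k'_{j}$ converge in $G$, and $a_{j}\in L$ acts on $\mathfrak{u}$ diagonally in a fixed basis, with eigenvalues in $(0,1]$. We may assume that these linear maps converge. Then $\gamma_{j}$ converges to a real analytic map on the connected dense open set $(\lim k'_{j})^{-1}Uf_{0}$. This map equals $x_{-}$ on one non-empty open subset and $x_{+}$ on another. So it is constant, and $x_{-}=x_{+}$.
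\end{proof}

\begin{proof}[Proof of Theorem A]
By Propositions \ref{prop:param} and \ref{prop:collar}, $\Lambda$ is a circle and we may assume that $\Gamma$ is discrete. Put $M=120(2g-1)$. By Theorem B with $r=1$, a wandering arc contains at most $M$ pairwise transverse points. If $\Gamma$ is trivial, or if $\Lambda$ does not contain $22$ pairwise transverse points, then Lemma \ref{lm:edges} gives case (1). Otherwise $\Gamma\cong\pi_{1}(F)$ by Proposition \ref{prop:group}, where $F$ is an annulus or has negative Euler characteristic.

If $F$ is an annulus, let $\delta$ generate $\Gamma$ and put $I=\Lambda$. In the other case Lemmas \ref{lm:p} and \ref{lm:conical} prove all of (4) except its last item. We then let $I$ be the fibre of $p$ over a parabolic point with stabiliser $\langle\delta\rangle$. In both cases $\gamma I\cap I=\emptyset$ for $\gamma\notin\langle\delta\rangle$, and the endpoints of $I$, if any, are fixed by $\delta$.

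Apply Lemma \ref{lm:wide} to $Z=\langle\delta\rangle$. It shows that $I$ is a union of at most $40$ edges and at most two wide components. Let $J\subset I$ be a wide component and let $A\subset J$ be the closed arc between a point $x$ and $\delta x$. The $\langle\delta\rangle$-translates of $A$ cover $J$, and every closed subarc of $A\setminus\{\delta x\}$ is wandering. So $A$ contains at most $M+1$ pairwise transverse points, and it is a union of at most $4(M+1)$ edges by Lemma \ref{lm:edges}. Since $8(M+1)+40\leq2000g$, we obtain (3) or (4).
\end{proof}

\begin{proof}[Proof of Corollary D]
Pass to a subsequence along which the invariant circles converge to some $\Lambda$. This set is invariant under the Zariski dense group $\Gamma$, so it is Zariski dense in $\F$. Being transverse to finitely many given flags is a non-empty Zariski open condition. Hence $\Lambda$ contains arbitrarily large transverse sets. The limit is thus non-degenerate and is not a finite union of edges. As $\Gamma$ is not abelian, we are in case (4) of Theorem A. The inverse of $p$ on the non-parabolic points is equivariant, and it sends cyclically ordered tuples to positive tuples by Lemma \ref{lm:chart} and (P1).
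\end{proof}

\subsection{The shape of the edges}
\begin{proof}[Proof of Theorem C]
For $\SO_{0}(2,d)$, the flags are the isotropic lines of $\R^{2,d}$, and two of them are transverse exactly when they are not orthogonal. The points of an edge therefore span a totally isotropic subspace, which has dimension at most two. So the edge is a light-like segment.

In the split case we use Lusztig's description of $\Nb$ (\cite[Section 2]{Lusztig}). Let $x_{i}(t)$ be the simple root subgroups and $s_{i}$ the simple reflections. Then $\Nb$ is the disjoint union, over the Weyl group, of the cells
\[
	U_{w}=\{x_{i_{1}}(t_{1})\cdots x_{i_{k}}(t_{k})\ |\ t_{j}>0\}\ ,\qquad w=s_{i_{1}}\cdots s_{i_{k}}\text{ reduced.}
\]
The cell of the longest element $w_{0}$, which has length $\ell$, is $N$. For $t>0$, the set $U_{w}x_{i}(t)$ lies in $U_{ws_{i}}$ if $ws_{i}$ is longer than $w$, and in $U_{w}$ otherwise.

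Let $\chi_{i}:U\to\R$ be the homomorphism that equals $t$ on $x_{i}(t)$ and vanishes on $x_{j}(t)$ for $j\neq i$. Call $u\in\Nb$ \emph{full} if $\chi_{i}(u)>0$ for every $i$. Every $x_{i}$ occurs in a full element, so right multiplication by it increases the length of the cell, unless the cell is $U_{w_{0}}$. A product of $\ell$ full elements therefore lies in $N$.

The edges in Theorem A come from Lemma \ref{lm:edges}, so each lies in a chart as in Lemma \ref{lm:chart}. Call a subarc $[x,y]$ full if $u(x)^{-1}u(y)$ is full. By the above, an edge does not contain $\ell$ consecutive full subarcs. Fullness is an open condition and passes to larger arcs. So the argument of Lemma \ref{lm:edges}, with fullness in place of transversality, divides the edge into at most $\ell$ arcs that are not full. On such an arc $[x,y]$ some $\chi_{i}\circ u$ is constant. Hence, for $z\in[x,y]$, the element $u(x)^{-1}u(z)$ is a product of elements $x_{j}(t)$ with $j\neq i$. These lie in a common maximal parabolic subgroup $P$ containing the stabiliser of $f_{0}$, so the projection of the arc to $G/P$ is constant.
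\end{proof}

\begin{remark}\label{rem:linear}
Scale a cubic differential with a single zero, of order $6g-6$. By \cite[Corollary B]{Nlimit}, the corresponding convex domains converge, after normalisation, to a regular polygon with $6g-3$ sides. The limit group is trivial. The flags formed by the sides and their midpoints are pairwise transverse. So the bound in Theorem B cannot be sublinear in $g$.
\end{remark}

\begin{remark}\label{rem:singular}
Let $\rho^{1},\rho^{2},\rho^{3}$ be Fuchsian representations with boundary maps $\xi^{1},\xi^{2},\xi^{3}$, the first two not conjugate. Let $\delta$ be a curve separating $S$ into $F$ and $F'$. Let $\tau$ be the Dehn twist that is the identity on $\pi_{1}(F)$ and conjugation by $\delta$ on $\pi_{1}(F')$. Consider $\rho_{n}=(\rho^{1},\rho^{2},\rho^{3}\circ\tau^{n})$, with values in $\PSL(2,\R)^{3}$. Its limits are non-degenerate, because the curves do not vary over the limit set of $\pi_{1}(F)$. On the open arc $\Omega\subset\bd$ cut off by the axis of $\delta$ on the side of $F'$, the maps $\tau^{n}$ converge to the attracting fixed point $\delta^{+}$. So $\Lambda$ contains the arc $\{(\xi^{1}(s),\xi^{2}(s),\xi^{3}(\delta^{+}))\ |\ s\in\Omega\}$. Its closure is an edge, and it is the graph of a singular homeomorphism. Thus in rank three the edges need not be piecewise smooth.
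\end{remark}

\end{document}
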